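\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Abb}{\mathbb{A}}\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Cbb}{\mathbb{C}}\newcommand{\Qbb}{\mathbb{Q}}
\newcommand{\Rbb}{\mathbb{R}}\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}\newcommand{\hhat}{\hat h}
\newcommand{\Dcal}{\mathcal{D}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ini}{in}\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\res}{res}

\begin{document}

\title[Dynamical Manin--Mumford for triangular maps]{The dynamical Manin--Mumford conjecture for triangular polynomial maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the dynamical Manin--Mumford and Bogomolov conjectures for triangular
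polynomial endomorphisms of $\Abb^k$, that is, iterated polynomial skew products,
for every $k$ and for subvarieties of every dimension. We also prove them for
hypersurfaces under arbitrary lower-order perturbations of the power map. The
proofs carry the smallness of heights to leading terms at infinity, where it
forces a hypersurface to be totally invariant.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Let $f$ be a polarized endomorphism of a complex projective variety. A
preperiodic subvariety contains a Zariski dense set of preperiodic
points~\cite{Fak03}. The \emph{dynamical Manin--Mumford conjecture} of
S.-W.~Zhang~\cite{Zh95} asks for the converse. Over $\overline\Qbb$, the
\emph{dynamical Bogomolov conjecture} asks for the same conclusion when the
points of arbitrarily small canonical height are dense. Complex multiplication
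produces counterexamples, so the general statements have to be
amended~\cite{GTZ}. For polynomial maps, the basic positive result is the following.

\begin{thm}[Ghioca--Nguyen--Ye \cite{GNY18,GNY19}]\label{thm:GNY}
Let $f=(p_1(x_1),\dots,p_k(x_k))$, where the $p_i$ are complex polynomials of the
same degree $d\ge2$. An irreducible subvariety of $\Abb^k$ with a Zariski dense
set of preperiodic points is preperiodic.
\end{thm}

Its proof compares equilibrium measures in one variable and depends on the
product structure. Ji--Yap~\cite{JY} recently obtained uniform versions for split
maps. The conjecture is also known for power maps~\cite{Lau}, for multiplication
on abelian varieties~\cite{Ray}, and for very general endomorphisms of
$\Pbb^k$~\cite{Fak14}. See Xie~\cite{Xie} for lifts of Frobenius, and
Gauthier--Zhang~\cite{GZ} for the analogous problem for H\'enon maps.

Less is known for \emph{regular} polynomial endomorphisms of $\Abb^k$, those which
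extend to endomorphisms of $\Pbb^k$. Dujardin--Favre--Ruggiero~\cite{DFR} treat
plane curves having a point at infinity that is not eventually superattracting.
Gauthier--Taflin~\cite{GT} obtain uniform bounds for subvarieties of bounded
degree, outside an exceptional hypersurface, when the map is general. Here we
prove both conjectures, in all dimensions and codimensions, for every tower of
polynomial skew products.

\subsection{Main results}

Fix $d\ge2$. We call $f=(f_1,\dots,f_k):\Abb^k\to\Abb^k$ \emph{triangular} if
\[
 f_i=c_ix_i^d+\sum_{j<d}a_{ij}(x_1,\dots,x_{i-1})\,x_i^j\qquad(1\le i\le k),
\]
where the $c_i$ are nonzero constants and the $a_{ij}$ are arbitrary polynomials.
We call $f$ \emph{monic} if, for some positive integer weights on the variables,
each $f_i$ is the sum of $x_i^d$ and terms of smaller weighted degree. A
triangular map becomes monic after a diagonal conjugacy: choose rapidly
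increasing weights. These maps are polarized on a weighted projective space, so
they have a canonical height $\hhat_f$.

\begin{thm}\label{thm:triangular}
Let $f$ be a triangular endomorphism of $\Abb^k_\Cbb$ and let $X\subset\Abb^k$ be an
irreducible subvariety.
\begin{enumerate}
\item The preperiodic points of $f$ are Zariski dense in $X$ if and only if $X$ is
preperiodic.
\item If $f$ and $X$ are defined over $\overline\Qbb$ and $X$ is not preperiodic,
then $\{z\in X(\overline\Qbb)\mid\hhat_f(z)\le\eps\}$ is not Zariski dense in $X$
for some $\eps>0$.
\end{enumerate}
\end{thm}

In codimension one, no invariant fibration is needed.

\begin{thm}\label{thm:monic}
Both assertions of Theorem~\ref{thm:triangular} hold when $f$ is monic and $X$ is
an irreducible hypersurface.
\end{thm}

We comment on the scope of these statements.
\begin{itemize}
\item Theorem~\ref{thm:GNY} is the case of constant $a_{ij}$. It is not used in the proof.
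\item If a triangular map is regular, then Theorem~\ref{thm:triangular} holds for
all subvarieties of $\Pbb^k$. Indeed, the induced map on the hyperplane at
infinity is triangular and regular in the chart $x_1\ne0$, so induction applies.
\item With equal weights, Theorem~\ref{thm:monic} covers all maps
$(x_i^d+r_i(x))_{i}$ with $\deg r_i<d$. This is the family studied by
Ingram~\cite{Ing}.
\item We do not prove the conjectures for all regular polynomial endomorphisms,
nor for all monic maps in codimension at least two.
\end{itemize}

Both conjectures are handled at once. Call $X$ \emph{small} if
$\{\hhat_f\le\eps\}$ is Zariski dense in $X$ for every $\eps>0$. Over $\Cbb$ we use
a Moriwaki height on a finitely generated field of definition. A subvariety with
dense preperiodic points is small. Theorem~\ref{thm:triangular} follows by
induction from the next statement.

\begin{thm}\label{thm:relative}
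Let $g$ be a monic endomorphism of $\Abb^{k-1}$ of degree $d$, and let
\[
 f(x,y)=\bigl(g(x),\;y^d+a_1(x)y^{d-1}+\dots+a_d(x)\bigr),\qquad \pi(x,y)=x,
\]
with arbitrary polynomials $a_i$. If $X\subset\Abb^k$ is irreducible and small and
$\overline{\pi(X)}$ is preperiodic under $g$, then $X$ is preperiodic under $f$.
\end{thm}

Together with Theorem~\ref{thm:monic}, this also settles both conjectures for
towers whose first floor is any monic map of the plane, such as
$(x^d+y,\,y^d+x,\,z^d+xyz)$.

Our last theorem allows arbitrary dynamics at infinity. Write
$\Pi=\Pbb^k\setminus\Abb^k$, and let $f_\Pi$ be the map induced on $\Pi$ by a
regular map $f$. An irreducible hypersurface is \emph{exceptional} if it is totally
invariant under an iterate.

\begin{thm}\label{thm:regular}
Let $f$ be a regular polynomial endomorphism of $\Abb^k$, $k\ge2$, and let $X$ be a
small irreducible hypersurface. Suppose that all components of
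$\overline X\cap\Pi$ are preperiodic under $f_\Pi$, and that one of them has no
exceptional forward image. Then $X$ is preperiodic.
\end{thm}

\begin{cor}\label{cor:regular}
Let $f$ be regular and defined over $\overline\Qbb$. Suppose that $f_\Pi$ has no
exceptional hypersurface and that its small irreducible hypersurfaces are
preperiodic. Then every small irreducible hypersurface for $f$ is preperiodic.
\end{cor}

By the Bogomolov conjecture for abelian varieties~\cite{Zh98}, this applies when
$f_\Pi$ is a Latt\`es map induced by multiplication by an integer, whatever the
lower-order terms of $f$.

\subsection{Strategy of the proofs}

Our passage to infinity has a parallel in Y.~Zhang's work on measure rigidity~\cite{YZ}. There
an identity of equilibrium measures is transported to $\Pi$ along local stable
manifolds. Since $f$ is totally ramified along $\Pi$, it turns into an algebraic
constraint on leading terms, which is then combined with the dynamics of $f_\Pi$.
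We likewise transport the smallness of $X$ to leading terms. Restriction to infinity is also the
starting point of~\cite{DFR}. In our case the transport is carried out by height
inequalities instead of stable manifolds, and superattracting orbits at infinity
cause no difficulty.

Suppose that $X$ is a small hypersurface which is not preperiodic. Let $P_n$ be an
equation of $f^n(X)$. Its degree $N_n$ tends to infinity.

\smallskip\noindent\textit{Step 1: Equations of small height. See Section~\ref{sec:heights}.}
The polynomials of degree at most $N$ have a basis of products of iterates whose
values at small points have height $O(\log N)$. Such bases are due to
Baker~\cite{Bak} and Looper~\cite{Loo}; see also Mavraki--Yap~\cite{MY}. In this
basis, the multiples of $P_n$ form a subspace of small height.

\smallskip\noindent\textit{Step 2: Rigidity at infinity. See Sections~\ref{sec:criterion}
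and~\ref{sec:hypersurfaces}.}
The bound passes to leading forms. On the other hand, the leading form of $P_n$
is essentially a high power of a polynomial $\sigma_n$ of bounded degree. The
tension between low height and high multiplicity is classical~\cite{BV}. Here it
forces $\sigma_n$ to take values in roots of unity at preperiodic points, and
Laurent's theorem shows that $\{\sigma_n=0\}$ is exceptional. For monic maps, the
Newton--Puiseux algorithm provides weights for which this is impossible.

\smallskip\noindent\textit{Step 3: Specialization over a base. See
Sections~\ref{sec:specialization} and~\ref{sec:skew}.}
In Theorem~\ref{thm:relative}, $X$ is a hypersurface in $B\times\Abb^1$, where $B$ is
invariant and possibly singular. We replace the weights by an invariant valuation
at infinity on $B$, in the spirit of Favre--Jonsson~\cite{FJ}. We show that the
residue of a rational function has height controlled by its values at small
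points. Step~2 can then be carried out for a polynomial in one variable.

\subsection*{Conventions and organization of the paper}

Density always refers to the Zariski topology. The letter $C$ denotes a constant
that may change from line to line. Sections~\ref{sec:heights}
and~\ref{sec:criterion} contain the common tools. Section~\ref{sec:hypersurfaces}
proves Theorems~\ref{thm:monic} and~\ref{thm:regular} and
Corollary~\ref{cor:regular}. Sections~\ref{sec:specialization} and~\ref{sec:skew}
prove Theorems~\ref{thm:relative} and~\ref{thm:triangular}, and do not depend on
Section~\ref{sec:hypersurfaces}.

\section{Heights and the dynamical basis}\label{sec:heights}

\subsection{Heights of vectors and subspaces}

Let $K\subset\Cbb$ be a finitely generated field over which our data are defined,
and let $\kk$ be its algebraic closure. We replace $K$ by a finite extension when
needed. Let $h$ be the Weil height if $K$ is a number field. Otherwise let $h$ be
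Moriwaki's height for a big polarization~\cite{Mor}. For a nonzero vector $a$,
\[
 h(a)=\int\log\max_i|a_i|_\omega\,d\omega .
\]
Here $\omega$ runs over a measured family of absolute values, satisfying the
product formula, on a finite extension of $K$ containing the $a_i$. We normalize
the archimedean ones to have total mass one. The Northcott property holds: a
projective space has finitely many points of bounded height over each finite
extension of $K$~\cite[Theorem~4.3]{Mor}.

For an affine point or a scalar $z$, put $h^+(z)=h(1:z)$. The height of one or
several matrices is that of the vector of all their entries. We use the following
standard facts without comment.
\begin{itemize}
\item We have $h(a\otimes b)=h(a)+h(b)$, and deleting coordinates does not increase $h$.
\item If each coordinate of $b$ is a signed sum of at most $r$ coordinates of $a$,
then $h(b)\le h(a)+\log r$.
\item A root $\alpha$ of a nonzero polynomial $Q$ satisfies $h^+(\alpha)\le h(Q)+\log2$.
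\item If $\alpha\neq0$ and $h^+(\alpha)=0$, then $\alpha$ is a root of unity.
\end{itemize}
The height $h(U)\ge0$ of a subspace $U\subset\kk^M$ is that of its Pl\"ucker vector.

\begin{lem}\label{lem:linear}
Let $U\subset\kk^M$ be a subspace of dimension $s$.
\begin{enumerate}
\item If $U$ has codimension $c\geq1$ and is cut out by linear forms of height at
most $H$, then $h(U)\le c(H+\log c)$.
\item If $s\geq1$, then $U$ contains a nonzero vector of height at most $h(U)$.
\item Let $T,T':\kk^M\to\kk^s$ have nonzero determinants $\Delta,\Delta'$ on the
same basis of $U$. Then $h(\Delta:\Delta')\le h(U)+s\bigl(h(T,T')+\log M\bigr)$.
\item Let $T_l:\kk^M\to\kk^{M_l}$, $1\le l\le r$, be nonzero linear maps that are
jointly injective on $U$. Put $U_l=T_l(U\cap\ker T_{l+1}\cap\dots\cap\ker T_r)$.
Then $\sum\dim U_l=s$ and
\[
 \sum_lh(U_l)\le h(U)+s\bigl(\max_lh(T_l)+\log M\bigr).
\]
\end{enumerate}
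\end{lem}

\begin{proof}
(1) Up to sign, the Pl\"ucker coordinates of $U$ are the maximal minors of $c$
independent forms from the given family.

(2) Up to sign and a common factor, the nonzero coordinates of a vector in a
reduced echelon basis are Pl\"ucker coordinates.

(3) By the Cauchy--Binet formula, $\Delta$ and $\Delta'$ are signed sums of at most
$M^s$ products of a Pl\"ucker coordinate of $U$ with $s$ matrix entries.

(4) Take a basis of $U$ adapted to the filtration by the kernels. Consider the
maximal minors of $(T_1,\dots,T_r)|_U$ that use $\dim U_l$ rows of $T_l$ for each
$l$. They are block triangular, so they form the tensor product of the Pl\"ucker
vectors of the $U_l$. By Cauchy--Binet, each is a signed sum of at most $M^s$
products of a Pl\"ucker coordinate of $U$ with $\dim U_l$ entries of each $T_l$.
\end{proof}

\subsection{Weighted regular maps}

Put $A=\kk[x_1,\dots,x_k]$. For $\theta\in\Rbb^k$ give $x^\gamma$ the degree
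$\theta\cdot\gamma$. For $P\in A$, let $\deg_\theta P$ be the largest degree of a
term of $P$, and let $\ini_\theta P$ be the sum of the terms of that degree. For a
polynomial map put $f_\theta=(\ini_\theta f_1,\dots,\ini_\theta f_k)$.

Let $w\in\Zbb_{>0}^k$. We say that $f$ is \emph{$w$-regular} of degree $d$ if
$\deg_wf_i=dw_i$ for all $i$ and $f_w^{-1}(0)=\{0\}$. Regular maps and monic maps
are examples. Such a map is finite, and it extends to a polarized endomorphism of
the weighted projective space $\Pbb(1,w)$. We recall three consequences.

First, if $B$ is irreducible and $f(B)=B$, then $f|_B$ has degree $d^{\dim B}$ and
its periodic points are dense~\cite[Theorem~5.1]{Fak03}. In particular, preperiodic
subvarieties have dense preperiodic points.

Second, the sets $\{f^a=f^b\}$ with $a\ne b$ are finite. Hence all complex
preperiodic points have coordinates in $\kk$.

Third, there is a canonical height $\hhat_f\ge0$ on $\Abb^k(\kk)$~\cite{CS,Mor}, with
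\[
 \hhat_f\circ f=d\,\hhat_f,\qquad \hhat_f\le C(h^++1),\qquad h^+\le C(\hhat_f+1).
\]
If $\psi$ is a polynomial map with $\psi\circ f=g\circ\psi$, where $g$ is weighted
regular of degree $d$, these relations give $\hhat_g\circ\psi\le C\hhat_f$. So
smallness does not depend on the weights. It is preserved by iteration, by forward
images, by polynomial conjugacies and by equivariant projections. A small point
is preperiodic, by the Northcott property.

It follows that Theorems~\ref{thm:triangular} and~\ref{thm:monic} reduce to
showing that a small $X$ is preperiodic.

\subsection{The dynamical basis}

Let $f$ be $w$-regular and put $A_N=\{P\in A\mid\deg_wP\le N\}$. The components of
$f_w$ form a weighted homogeneous regular sequence. Hence $A$ is a free module
over $f_w^*A$, with a finite basis $\Dcal\ni1$ consisting of monomials. For monic
$f$ we take $\Dcal=\{x^\gamma\mid0\le\gamma_i<d\}$. An \emph{$f$-word} is a product
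\[
 \prod_{j\ge0}m_j\circ f^j,\qquad m_j\in\Dcal,\quad m_j=1\text{ for large }j.
\]
Call $\theta\in\Rbb^k$ \emph{admissible} if $\theta=w$, or if $f_w$ is the power map
and $\deg_\theta f_i=d\theta_i$ for all $i$. Negative entries are allowed. In both
cases $f_\theta$ is $w$-regular and $(f_\theta)_w=f_w$.

Let $\Nm_f:A\to A$ be the norm of the finite map $f$, so that
$\dv\Nm_f(P)=f_*\dv P$.

\begin{lem}\label{lem:words}
Let $\theta$ be admissible and let $N\ge2$.
\begin{enumerate}
\item The $f$-words form a basis of $A$, and those in $A_N$ form a basis of $A_N$.
If $P$ is written in this basis, then $\ini_\theta P$ is obtained by keeping the
words of largest $\theta$-degree and replacing them by the corresponding
$f_\theta$-words.
\item For $P\ne0$ we have $\deg_\theta\Nm_f(P)=d^{k-1}\deg_\theta P$ and
$\ini_\theta\Nm_f(P)=\Nm_{f_\theta}(\ini_\theta P)$.
\item If $\hhat_f(z)\le1/N$, the vector of values at $z$ of the words in $A_N$ has
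height at most $C\log N$, where $C$ depends only on $f$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Iterating $A=\bigoplus_{m\in\Dcal}m\,f_w^*A$ and inducting on the degree shows
that the $f_w$-words form a homogeneous basis. Since $f_\theta$ is dominant,
$\ini_\theta(Q\circ f)=(\ini_\theta Q)\circ f_\theta$ for all $Q$. So the initial
form of an $f$-word is the corresponding $f_\theta$-word. Taking $\theta=w$ gives
the first assertion. Applied to $f_\theta$, that assertion shows that the
$f_\theta$-words are linearly independent, which gives the second one.

(2) By (1), $\Dcal$ is a basis of $A$ over $f^*A$, and $\#\Dcal=d^k$. Write
$Pm=\sum_{m'}m'\,(a_{mm'}\circ f)$, so that $\Nm_f(P)=\det(a_{mm'})$. Again by (1),
\[
 d\deg_\theta a_{mm'}\le\deg_\theta P+\deg_\theta m-\deg_\theta m'.
\]
The homogeneous parts of the $a_{mm'}$ that attain this bound form the analogous
matrix for $\ini_\theta P$ and $f_\theta$. Its determinant is nonzero, and (2) follows.

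(3) A word in $A_N$ has $m_j=1$ when $d^j>N$. For $d^j\le N$ we have
$\hhat_f(f^j(z))\le1$, so $(m(f^j(z)))_{m\in\Dcal}$ has bounded height. Our vector
is a subvector of the tensor product of these $O(\log N)$ vectors.
\end{proof}

From now on, heights of subspaces of $A_N$ are computed in the basis of words.

\begin{lem}\label{lem:ideal}
Let $X$ be irreducible and small. The space $I_N(X)$ of elements of $A_N$ that
vanish on $X$ has height at most $CN^k\log N$, where $C$ depends only on $f$. If
infinitely many terms of the sequence $f^n(X)$ are cut out by elements of one
fixed $A_N$, then $X$ is preperiodic.
\end{lem}

\begin{proof}
The space $I_N(X)$ is cut out by the evaluations at the points of $X$ with
$\hhat_f\le1/N$. The bound follows from Lemmas~\ref{lem:linear}(1)
and~\ref{lem:words}(3). The spaces $I_N(f^n(X))$ are defined over $K$ and have
bounded height, so there are finitely many of them.
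\end{proof}

\section{A criterion for exceptional hypersurfaces}\label{sec:criterion}

In this section $F$ is a $w$-regular map of $\Abb^k$, with $k\ge1$. It will play
the role of the dynamics at infinity.

\subsection{Taylor coefficients at preperiodic points}

For integers $N\ge R\ge0$ and a point $q$, define $T_q:A_N\to A_R$ by sending $Q$
to the sum of the terms of $Q(q+x)$ of $w$-degree at most $R$. We use the basis of
$F$-words in the source and the monomial basis in the target. For $P\in A_{N-R}$,
\begin{equation}\label{eq:det}
 \det\bigl(A_R\ni Q\longmapsto T_q(PQ)\in A_R\bigr)=P(q)^{\dim A_R}.
\end{equation}
Indeed, translation by $q$ is unipotent on $A_R$. Truncated multiplication by
$P(q+x)$ is triangular, with diagonal entries $P(q)$.

\begin{lem}\label{lem:taylor}
Let $q,q'$ be preperiodic under $F$, and let $\eta>0$. There is $\eps\in(0,1)$ such
that $h(T_q,T_{q'})\le\eta N$ whenever $N$ is large and $R\le\eps N$.
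\end{lem}

\begin{proof}
For each $\omega$, work in a complete algebraically closed extension and put
$\|z\|=\max(1,|z_i|_\omega^{1/w_i})$. There is an integrable function
$c=c(\omega)\ge0$ with $\log\|F(z)\|\le d\log\|z\|+c$. Hence
\[
 \log\|F^j(z)\|\le d^j(\log\|z\|+c).
\]
The orbits of $q$ and $q'$ are finite. Enlarging $c$, we may therefore assume that
$\log\|z\|\le c$ on the closed unit polydiscs centered at their points.

Fix $\ell\ge1$. There is an integrable $c_\ell\ge0$ such that each $F^j$ with
$j\le\ell$ maps the polydisc of radius $e^{-c_\ell}$ about $q$ into the unit
polydisc about $F^j(q)$, and likewise for $q'$. On these two polydiscs,
$\log\|F^j\|$ is at most $c$ for $j\le\ell$, and at most $2d^{j-\ell}c$ for
$j>\ell$. So every word $u\in A_N$ satisfies $\log|u|\le C(\ell+Nd^{-\ell})c$ there,
with $C$ independent of $\ell$. By Cauchy's inequalities, its Taylor coefficients
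of order at most $R$ satisfy the same bound with $Rc_\ell$ added. Integration gives
\[
 h(T_q,T_{q'})\le C(\ell+Nd^{-\ell})+C_\ell R .
\]
Choose first $\ell$ large and then $\eps$ small.
\end{proof}

\subsection{Polynomials with unit values}

We set $h(a:b)=0$ when $ab=0$.

\begin{prop}\label{prop:rigidity}
Let $(\sigma_n)$ be nonzero polynomials of bounded degree, defined over one finite
extension of $K$. Suppose that $h(\sigma_n(q):\sigma_n(q'))\to0$ for all
preperiodic points $q,q'$ of $F$. Then, for large $n$, every irreducible component
of $\{\sigma_n=0\}$ is exceptional for $F$.
\end{prop}

\begin{proof}
Choose a finite set of preperiodic points on which evaluation is injective for
polynomials of the given degrees. The vectors of values of the $\sigma_n$ on this
set have bounded height. So there are finitely many $\sigma_n$ up to scalars, and
for large $n$ the polynomial $\sigma=\sigma_n$ occurs infinitely often up to
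scalars. Then $h(\sigma(q):\sigma(q'))=0$ for all preperiodic $q,q'$. After
rescaling, every nonzero value of $\sigma$ at a preperiodic point is a root of unity.

For each $J$, the rational map
$(\sigma\circ F^j)_{0\le j\le J}:\Abb^k\dashrightarrow\mathbb G_m^{J+1}$ thus sends a
dense set to torsion points. By Laurent's theorem~\cite{Lau}, an irreducible
subvariety of a torus with dense torsion points is a translate of a subtorus. The
closure of the image has dimension at most $k$. Hence the divisors
$\dv(\sigma\circ F^j)$, $j\ge0$, span a $\Qbb$-vector space of dimension at most
$k$, and the set $\mathcal S$ of their irreducible components is finite.

For $Z\in\mathcal S$, the components of $F^{-1}(Z)$ form a nonempty subset of
$\mathcal S$. Since $F$ is finite, these subsets are pairwise disjoint. So $F^{-1}$
permutes $\mathcal S$.
\end{proof}

\section{Small hypersurfaces}\label{sec:hypersurfaces}

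\subsection{Passage to initial forms}

\begin{prop}\label{prop:initial}
Let $f$ be $w$-regular, let $\theta$ be admissible, and put $F=f_\theta$. Let
$P$ be an irreducible polynomial such that $X=\{P=0\}$ is small and not
preperiodic. Suppose that for each irreducible component $Z$ of
$\{\ini_\theta P=0\}$ the hypersurfaces $F^n(Z)$ have bounded degree. Then
$F^n(Z)$ is exceptional for all such $Z$ and all large $n$.
\end{prop}

\begin{proof}
Let $P_n$ be an irreducible equation of $f^n(X)$. Put $N_n=\deg_wP_n$ and
$\widetilde P_n=\ini_\theta P_n$. By Lemma~\ref{lem:ideal}, $N_n\to\infty$.

\smallskip\noindent\textbf{Step 1: The height estimate.}
We claim that for all preperiodic points $q,q'$ of $F$,
\begin{equation}\label{eq:o}
 h\bigl(\widetilde P_n(q):\widetilde P_n(q')\bigr)=o(N_n).
\end{equation}
Fix $\eta>0$ and take $\eps$ from Lemma~\ref{lem:taylor}. Put
$R=\lfloor\eps N_n\rfloor$, $N=N_n+R$ and $s=\dim A_R$. Then $s\ge c_\eps N^k$ with
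$c_\eps>0$. The space $U=I_N(f^n(X))$ equals $P_nA_R$, and
$h(U)\le CN^k\log N$ by Lemma~\ref{lem:ideal}.

Group the words in $A_N$ by increasing $\theta$-degree, and apply
Lemma~\ref{lem:linear}(4) to the corresponding coordinate projections. Read
$\widetilde U=\bigoplus U_l$ in the basis of $F$-words. By Lemma~\ref{lem:words}(1),
it is the span of the initial forms of the elements of $U$. It contains
$\widetilde P_nx^\gamma$ for every monomial $x^\gamma\in A_R$, and it has dimension
$s$. Therefore
\[
 \widetilde U=\widetilde P_nA_R,\qquad h(\widetilde U)=\sum_lh(U_l)\le CN^k\log N .
\]
We may assume that $\widetilde P_n(q)\widetilde P_n(q')\ne0$. Then
\eqref{eq:det} and Lemma~\ref{lem:linear}(3) give, for large $n$,
\[
 s\,h\bigl(\widetilde P_n(q):\widetilde P_n(q')\bigr)\le CN^k\log N+s\,\eta N .
\]
Divide by $s$. Since $N\le2N_n$ and $\eta$ is arbitrary, \eqref{eq:o} follows.

\smallskip\noindent\textbf{Step 2: Extracting roots.}
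The norm $\Nm_f(P_n)$ is a constant times a power of $P_{n+1}$. By
Lemma~\ref{lem:words}(2), the exponent is $d^{k-1}N_n/N_{n+1}$, and
\[
 \frac{\dv\widetilde P_n}{N_n}=\frac{(F^n)_*\dv\widetilde P_0}{d^{n(k-1)}N_0}.
\]
Write $\deg_wZ$ for the $w$-degree of an irreducible equation of $Z$. The same
lemma, applied to $F$, gives
\[
 d^{-n(k-1)}(F^n)_*Z=\frac{\deg_wZ}{\deg_wF^n(Z)}\,F^n(Z).
\]
The denominators are bounded. So there is an integer $a\geq1$, independent of $n$,
such that $(a/N_n)\dv\widetilde P_n=\dv\sigma_n$ for a polynomial $\sigma_n$ of
bounded degree. We may take the $\sigma_n$ over a finite extension of $K$ over
which the components $Z$ are defined. By \eqref{eq:o}, they satisfy the hypothesis
of Proposition~\ref{prop:rigidity}. The components of $\{\sigma_n=0\}$ are the
hypersurfaces $F^n(Z)$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:regular} and Corollary~\ref{cor:regular}}

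\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $\theta=w=(1,\dots,1)$. Then $F$ is a homogeneous lift of $f_\Pi$, and the
hypersurfaces $Z$ are the cones over the components of $\overline X\cap\Pi$. They
are preperiodic, and one of them never becomes exceptional. By
Proposition~\ref{prop:initial}, $X$ is preperiodic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
By Zhang's inequalities~\cite[Theorem~1.10]{Zh95}, the canonical height of a
subvariety of $\Pbb^k$ is nonnegative, and it vanishes exactly when the subvariety
is small. The equation of $\Pi$ has canonical norm at most one at every place. So
the induction formula for heights gives
$\hhat_f(\overline X\cdot\Pi)\le\hhat_f(\overline X)$, as in~\cite[\S1]{DFR}. If $X$
is small, the components of $\overline X\cap\Pi$ are therefore small, hence
preperiodic. Apply Theorem~\ref{thm:regular}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:monic}}

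We may assume $k\ge2$. Suppose that $P$ is irreducible and that $X=\{P=0\}$ is small
and not preperiodic. The set of positive real weights for which the initial map of
$f$ is the power map is an open cone. Choose $\theta^0$ in it with
$\Qbb$-linearly independent entries. Then $\ini_{\theta^0}P$ is a nonconstant
monomial. After renumbering, it is divisible by $y=x_k$. Write
$x=(x_1,\dots,x_{k-1})$ and $\theta^0=(\theta',t_0)$.

\smallskip\noindent\textbf{Step 1: Lowering the weight of $y$.}
For $t\le t_0$ and $i<k$ we have $\ini_{(\theta',t)}f_i=x_i^d$. The numbers $t\le t_0$
such that
\[
 \ini_{(\theta',t)}f_k=y^d\qquad\text{and}\qquad\ini_{(\theta',t)}P=\ini_{\theta^0}P
\]
form an interval $(\tau,t_0]$. If $\tau=-\infty$, then $y^d\mid f_k$ and $y\mid P$.
In that case $X=\{y=0\}$ is invariant, contrary to our assumption.

So $\tau$ is finite and $\theta=(\theta',\tau)$ is admissible. Put
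$F=f_\theta=(x_1^d,\dots,x_{k-1}^d,F_k)$. By the definition of $\tau$,
\begin{equation}\label{eq:wall}
 F_k\ne y^d\qquad\text{or}\qquad\ini_\theta P\text{ is not a monomial.}
\end{equation}
The lattice $\{\gamma\in\Zbb^k\mid\theta\cdot\gamma=0\}$ is generated by a single
vector $\beta$, and $\beta_k\ne0$. Hence distinct monomials of the same
$\theta$-degree have distinct degrees in $y$. Moreover, up to scalars, the
irreducible $\theta$-homogeneous polynomials are the variables and the binomials
with coprime terms whose exponents differ by $\beta$. They have bounded degree.

\smallskip\noindent\textbf{Step 2: The initial map is a translated power map.}
Factors and $F$-norms of $\theta$-homogeneous polynomials are $\theta$-homogeneous.
So Proposition~\ref{prop:initial} applies.

The line $\ell=\{x_1=\dots=x_{k-1}=1\}$ is $F$-invariant, and $F$ acts on it by the
monic polynomial $p(y)=F_k(1,\dots,1,y)$ of degree $d$. Since $\ini_\theta P$
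involves $y$, its zero set has a component $Z$ different from the hyperplanes
$\{x_i=0\}$, $i<k$. These hyperplanes are totally invariant, so $F^n(Z)$ is not one
of them. It therefore meets $\ell$ in a nonempty finite set. For large $n$, this
set is backward invariant under an iterate of $p$. Hence
\[
 p(y)=(y-c)^d+c\qquad\text{and}\qquad F^n(Z)\cap\ell=\{y=c\}
\]
for some $c\in\kk$.

Suppose that $c=0$. Then $F$ is the power map. By \eqref{eq:wall} we may choose $Z$
to be defined by a binomial. The same is then true of $F^n(Z)$, which meets $\ell$
at a point with $y\ne0$. This contradiction shows that $c\ne0$.

Consequently, $F_k$ has a term $-dc\,x^\gamma y^{d-1}$ with
$\gamma\in\Zbb_{\ge0}^{k-1}$. By homogeneity,
\[
 \tau=\theta'\cdot\gamma,\qquad F_k=(y-cx^\gamma)^d+cx^{d\gamma}.
\]

\smallskip\noindent\textbf{Step 3: Descent.}
Conjugate by $(x,y)\mapsto(x,y-cx^\gamma)$. For $\tau<t\le t_0$, this does not change
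the initial forms of $f$ and $P$ for the weight $(\theta',t)$. So the new pair
satisfies the same assumptions, with the same $\theta^0$ and a threshold
$\tau_1\le\tau$. Its initial map for the weight $\theta$ is the power map. By
Step~2, this excludes $\tau_1=\tau$.

Repeating the argument gives an infinite strictly decreasing sequence in
$\theta'\cdot\Zbb_{\ge0}^{k-1}$. This is impossible, since the entries of $\theta'$
are positive. \qed

\section{Specialization at an invariant valuation}\label{sec:specialization}

In this section $g$ is a monic map of degree $d$, and $B$ is an irreducible
subvariety of dimension $m\ge1$ with $g(B)=B$. Put $L=\kk(B)$. Valuations are
trivial on $\kk$ and may have higher rank. We write $\res$ for the residue map.

\subsection{An invariant valuation at infinity}

\begin{lem}\label{lem:valuation}
After replacing $g$ by an iterate, and $d$ by its degree, there is a valuation $v$
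on $L$ with residue field $\kk$ and value group $\Gamma\simeq\Zbb^m$ such that
$v\circ g^*=d\,v$. For every $n$, it is the only extension to $L$ of its
restriction to $(g^n)^*L$.
\end{lem}

\begin{proof}
Let $w$ be weights for which $g_w$ is the power map. Then $g$ lifts to a finite
endomorphism of the normalization of the closure of $B$ in $\Pbb(1,w)$. Pullback by
this endomorphism multiplies the divisor at infinity by $d$. After iterating, one
of its components $E$ satisfies $g^*E=dE$.

The image of $E$ in $\Pbb(w)$ has dimension $m-1$. Let $I$ be the set of indices of
the homogeneous coordinates that do not vanish identically on it. For $i\in I$, the
function $x_i$ has a pole along $E$, and $g^*x_i/x_i^d$ restricts to $1$ on $E$. Put
$u_1=1/x_i$ for some $i\in I$. Among the Laurent monomials of weight zero in the
$x_i$, $i\in I$, choose $u_2,\dots,u_m$ whose restrictions form a transcendence
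basis of $\kk(E)$.

The lexicographic monomial valuation on $\kk(u_2,\dots,u_m)$ has finitely many
extensions to $\kk(E)$. Composing $\operatorname{ord}_E$ with them gives a nonempty
finite set $\mathcal V$ of valuations on $L$. We view them as taking values in the
lexicographically ordered group $\Qbb^m$, with $u_1,\dots,u_m$ sent to the standard
basis. Since $L$ is finite over $\kk(u_1,\dots,u_m)$, each has residue field $\kk$
and value group isomorphic to $\Zbb^m$. Every $g^*u_j/u_j^d$ restricts to $1$ on
$E$, so $v\mapsto d^{-1}v\circ g^*$ maps $\mathcal V$ to itself. Take a periodic
point of this map.

The last assertion holds because $[\Gamma:d^n\Gamma]=d^{mn}=[L:(g^n)^*L]$.
\end{proof}

\subsection{Relations of small height}

The next lemma is used in both propositions below. Degrees of polynomials in its
statement are ordinary degrees.

\begin{lem}\label{lem:relations}
Let $Z$ be an irreducible $m$-dimensional subvariety of an affine space, and let
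$c>0$. There are an integer $\nu\ge1$ and a constant $C$ with the following property.

Let $N\ge2$, $H\ge0$ and $cN^m\le r\le N^m/c$. Let $u_1,\dots,u_r$ be polynomials of
degree at most $N$. Let $\varphi=a/a'$ be a rational function on $Z$, where $a,a'$
have degree at most $N/\nu$. Assume that the points $z\in Z$ with
\[
 a'(z)\neq0,\qquad h^+(u_1(z),\dots,u_r(z))\le H,\qquad h^+(\varphi(z))\le H
\]
are dense. Put
\[
 U=\Bigl\{Q=(Q_1,\dots,Q_r)\in\kk[Y]^r\Bigm|\deg Q_i\le\nu,\
 \sum_i u_iQ_i(\varphi)=0\text{ on }Z\Bigr\}.
\]
Let $S_1,\dots,S_r$ be independent linear forms on $\kk^r$ of height at most $H$.
Let $\alpha_1,\dots,\alpha_r\in\kk$ be such that the polynomial $S_l(Q)$ vanishes at
$\alpha_l$ whenever $Q\in U$ and $S_{l+1}(Q)=\dots=S_r(Q)=0$. Then
$h^+(\alpha_l)\le C(H+\log N)$ for some $l$.
\end{lem}

\begin{proof}
The polynomials $u_ia^j(a')^{\nu-j}$ have degree at most $2N$. So $U$ has
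codimension at most $C_0N^m$, where $C_0$ depends only on $Z$. Choose
$\nu\ge2C_0/c$. Then $\dim U\ge(\nu+1)r/2$.

The space $U$ is cut out by evaluation at the given dense set. These linear forms
have height at most $(\nu+1)H$. Lemma~\ref{lem:linear}(1) gives
$h(U)\le Cr(H+\log N)$.

Apply Lemma~\ref{lem:linear}(4) to the maps $Q\mapsto S_l(Q)$. The resulting spaces
$U_l$ have dimension at most $\nu+1$, so at least $r/2$ of them are nonzero. Their
heights add up to at most $Cr(H+\log N)$. By Lemma~\ref{lem:linear}(2), some $U_l$
contains a nonzero polynomial of height at most $C(H+\log N)$. This polynomial
vanishes at $\alpha_l$.
\end{proof}

\subsection{Small fibers and heights of residues}

\begin{prop}\label{prop:fibers}
Let $f$ and $\pi$ be as in Theorem~\ref{thm:relative}. Let $X$ be irreducible and
small, with $\overline{\pi(X)}=B$ and $\dim X=m$. For every $\eps>0$ there are
$\delta>0$ and a dense open subset $B^\circ\subset B$ such that
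\[
 z\in X,\quad\pi(z)\in B^\circ,\quad\hhat_g(\pi(z))\le\delta
 \qquad\Longrightarrow\qquad\hhat_f(z)\le\eps .
\]
\end{prop}

\begin{proof}
Restrict to $B$ the polynomials in $x$ of weighted degree at most $N$. Choose
$g$-words $u_1,\dots,u_r$ of weighted degree at most $N$ whose restrictions form a
basis of the resulting space. For large $N$ we have $cN^m\le r\le N^m/c$, with
$c>0$ independent of $N$. Let $\nu$ be given by Lemma~\ref{lem:relations} for $Z=X$.

Let $j$ be large and put $\varphi=y\circ f^j$. Take $N=C_1d^j$, where the integer
$C_1$ is independent of $j$ and $\deg\varphi\le N/\nu$. Since $X$ is small, the
density hypothesis of Lemma~\ref{lem:relations} holds with $H=O(j)$, by
Lemma~\ref{lem:words}(3).

Let $\Sigma$ be the set of $b\in B$ with $\hhat_g(b)\le1/N$ above which there is a
point $z\in X$ with $h^+(\varphi(z))>C_2j$. Suppose that $\Sigma$ is dense. Choose
$b_1,\dots,b_r\in\Sigma$ such that the matrix $(u_i(b_l))$ is invertible, and
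corresponding points $z_l$. Put
\[
 S_l(Q)=\sum_iu_i(b_l)Q_i,\qquad\alpha_l=\varphi(z_l).
\]
Then $h(S_l)=O(j)$, and $S_l(Q)$ vanishes at $\alpha_l$ for every $Q\in U$. This
contradicts Lemma~\ref{lem:relations} once $C_2$ is large enough, independently of $j$.

Put $B^\circ=B\setminus\overline\Sigma$ and $\delta=1/N$. For $z$ as in the
statement, $h^+(g^j(\pi(z)))=O(1)$ and $h^+(\varphi(z))\le C_2j$. Thus
$\hhat_f(z)=d^{-j}\hhat_f(f^j(z))=O(jd^{-j})$, which is at most $\eps$ for large $j$.
\end{proof}

\begin{prop}\label{prop:specialization}
Let $v$ be as in Lemma~\ref{lem:valuation}. Let $B'\to B$, $b'\mapsto b$, be a
dominant generically finite morphism of irreducible affine varieties, and extend
$v$ to $\kk(B')$. There is a constant $C$ with the following property. Let
$\varphi\in\kk(B')$ satisfy $v(\varphi)=0$. Suppose that for every $\delta>0$ the
points $b'$ with $\hhat_g(b)\le\delta$ and $h^+(\varphi(b'))\le H$ are dense. Then
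\[
 h^+(\res\varphi)\le CH .
\]
\end{prop}

\begin{proof}
Embed $B'$ in an affine space so that the map to $B$ is a coordinate projection.
Choose polynomials $t_1,\dots,t_m$ on $B$ whose values under $v$ are
$\Qbb$-linearly independent. For $\gamma\in\{0,\dots,d^J-1\}^m$, write
$\gamma_i=\sum_j\gamma_{ij}d^j$ in base $d$ and put
\[
 u_\gamma=\prod_{i=1}^m\prod_{j<J}(t_i\circ g^j)^{\gamma_{ij}}.
\]
Since $v\circ g^*=dv$, the values $v(u_\gamma)=\sum\gamma_iv(t_i)$ are pairwise
distinct. These $r=d^{mJ}$ polynomials have degree at most $N=C_1d^J$, with $C_1$
independent of $J$. Their vector of values has height $O(J)$ at points with
$\hhat_g(b)\le d^{-J}$. Number them so that $v(u_1)>\dots>v(u_r)$.

For a large integer $e$, apply Lemma~\ref{lem:relations} to $Z=B'$, the function
$\varphi^e$, and the forms $S_l(Q)=Q_l$. The condition on degrees holds for some
$J=\log_de+O_\varphi(1)$. Suppose that $Q\in U$ and $Q_{l+1}=\dots=Q_r=0$. Dividing
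the relation by $u_l$ and taking residues shows that $Q_l$ vanishes at
$(\res\varphi)^e$. Hence
\[
 e\,h^+(\res\varphi)\le C(eH+J),
\]
with $C$ independent of $\varphi$ and $e$. Divide by $e$ and let $e\to\infty$.
\end{proof}

\section{Skew products and triangular maps}\label{sec:skew}

\subsection{Proof of Theorem~\ref{thm:relative}}

Suppose that $X$ is not preperiodic. Replacing $X$ by a forward image and $f$ by an
iterate, we may assume that $B=\overline{\pi(X)}$ is $g$-invariant. Then $X$ is
neither a point nor $B\times\Abb^1$, so $\dim X=\dim B=m\ge1$. After iterating again,
let $v$ be given by Lemma~\ref{lem:valuation}. Extend it to an algebraic closure
$\overline L$ of $L=\kk(B)$. Conjugating by $(x,y)\mapsto(x,y+a_1(x)/d)$, we may
also assume that $a_1=0$.

Put $X_n=f^n(X)$ and $L_n=\kk(X_n)$. Let $P_n\in L[y]$ be the monic minimal polynomial
of $y|_{X_n}$, of degree $D_n=[L_n:L]$. The degree $\delta_n$ of $f^n:X\to X_n$ satisfies
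\begin{equation}\label{eq:degrees}
 \delta_nD_n=d^{mn}D_0 .
\end{equation}
Measure degrees of subvarieties with a very ample multiple of the polarization.
The projection formula gives $\delta_n\deg X_n=d^{mn}\deg X$, so $\deg X_n/D_n$ is
constant. A projective variety is cut out by forms of degree at most its own
degree. Hence Lemma~\ref{lem:ideal} shows that $D_n\to\infty$.

\smallskip\noindent\textbf{Step 1: The polynomial at infinity.}
Let $\rho$ be the minimum of the elements $v(a_i)/i$, for $2\le i\le d$, and
$v(\lambda)$, for the roots $\lambda\in\overline L$ of $P_0$. If $\rho=\infty$, then
$X=B\times\{0\}$ is invariant. So $\rho\in\Gamma\otimes\Qbb$.

Let $\kappa$ be the order of $\rho$ modulo $\Gamma$. Choose $t_0\in L$ with
$v(t_0)=\kappa\rho$, and multiply it by a constant so that $g^*t_0/t_0^d$ has
residue $1$. Choose $t\in\overline L$ with $t^\kappa=t_0$. Define
\[
 p(Y)=Y^d+\sum_{i=2}^dc_iY^{d-i},\qquad c_i=\res(a_i/t^i).
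\]
For every $j$, the residue of $(a_i\circ g^j)/t^{id^j}$ is also $c_i$. This is clear
if $v(a_i)>i\rho$. Otherwise $\kappa\mid i$, and we apply $(g^j)^*$, which preserves
residues, to $a_i/t_0^{i/\kappa}$. Put $y_j=y\circ f^j\in L[y]$. By induction on $j$,
\begin{equation}\label{eq:reduction}
 t^{-d^j}y_j(tY)\text{ has $v$-integral coefficients and reduces to the iterate }p^j(Y).
\end{equation}

\smallskip\noindent\textbf{Step 2: The curves $X_n$ at infinity.}
We claim that $t^{-D_n}P_n(tY)$ is $v$-integral, and that its reduction
$\widetilde P_n$ satisfies
\begin{equation}\label{eq:power}
 \widetilde P_n^{\,\kappa D_0}=\sigma_n^{D_n},\qquad
 \sigma_n(Y)=\prod_{\widetilde P_0(\xi)=0}\bigl(Y^\kappa-p^n(\xi)^\kappa\bigr).
\end{equation}
Here the roots $\xi$ are counted with multiplicity.

Each root of $P_n$ defines an embedding $L_n\to\overline L$, hence an extension $u$
of $v$ to $L_n$. The residue fields all equal $\kk$, which has characteristic zero.
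So there is no defect, and the number of roots inducing $u$ is its ramification
index $e(u)$ over $L$.

An extension $u_0$ of $v$ to $L_0$ gives the extension $u=d^{-n}u_0\circ(f^n)^*$ to
$L_n$. We write $u_0\mapsto u$. By the uniqueness in Lemma~\ref{lem:valuation}, the
valuations $u_0$ are all the extensions to $L_0$ of the restriction of $v$ to
$(g^n)^*L$. Counting ramification in the tower
$(g^n)^*L\subset(f^n)^*L_n\subset L_0$ gives, for each $u$,
\[
 \delta_n\,e(u)=d^{mn}\sum_{u_0\mapsto u}e(u_0).
\]
By \eqref{eq:degrees}, the proportion of the roots of $P_n$ that induce $u$ equals
the proportion of the roots of $P_0$ that induce some $u_0\mapsto u$.

Let $\lambda$ be a root of $P_n$ inducing $u$, and let $\lambda_0$ be a root of $P_0$
inducing $u_0\mapsto u$. The map $(f^n)^*$ sends $y^\kappa/t_0$ to
$y_n^\kappa/(t_0\circ g^n)$. So \eqref{eq:reduction} gives
\[
 v(\lambda)\ge\rho,\qquad\res(\lambda/t)^\kappa=p^n\bigl(\res(\lambda_0/t)\bigr)^\kappa .
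\]
In particular, $\widetilde P_n$ is defined. Its coefficient of $Y^{D_n-i}$ vanishes
unless $i\rho\in\Gamma$, that is, unless $\kappa\mid i$. Its multiset of roots is
therefore stable under the $\kappa$-th roots of unity. Hence
$\widetilde P_n^{\,\kappa}=\prod_\lambda\bigl(Y^\kappa-\res(\lambda/t)^\kappa\bigr)$, and
the equality of proportions gives \eqref{eq:power}.

\smallskip\noindent\textbf{Step 3: The height estimate.}
Let $q,q'$ be preperiodic under $p$. We claim that
\begin{equation}\label{eq:o2}
 h\bigl(\widetilde P_n(q):\widetilde P_n(q')\bigr)=o(D_n).
\end{equation}
Fix $\eta>0$, and take $\eps$ from Lemma~\ref{lem:taylor} for $F=p$ and $w=1$. Let
$n$ be large, with $\widetilde P_n(q)\widetilde P_n(q')\ne0$. Put
\[
 D=D_n,\qquad R=\lfloor\eps D\rfloor,\qquad N=D+R,\qquad s=R+1 .
\]
The constants below are independent of $n$ and $\eta$. We construct a rational
function whose residue is $(\widetilde P_n(q)/\widetilde P_n(q'))^s$.

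For $0\le i\le N$, with digits $i_j$ in base $d$, put $e_i=\prod_jy_j^{i_j}$. This
is an $f$-word of weighted degree $O(D)$, monic of degree $i$ in $y$. Write
\[
 y^lP_n=\sum_{i=0}^Nm_{li}\,e_i,\qquad m_{li}\in L,\quad0\le l\le R .
\]
By \eqref{eq:reduction}, the monic polynomials $t^{-i}e_i(tY)$ are integral and
reduce to the $p$-words. So the elements $m_{li}t^{i-l-D}$ are integral, and their
residues are the coordinates of $Y^l\widetilde P_n$ in the basis of $p$-words.

The values of $t^i$ at small points may have height of order $i$, which is too
large. We replace $t^i$ by
\[
 \zeta_i=t^{\,i-\kappa i'}\prod_j(t_0\circ g^j)^{i'_j},
\]
where $i'=\lfloor i/\kappa\rfloor$ has digits $i'_j$ in base $d$. Then
$\res(\zeta_i/t^i)=1$. Regard $T_q$ as a constant matrix of size $s\times(N+1)$. Let
$\Delta_q\in L(t)$ be the determinant of the $s$ vectors
\[
 T_q\bigl((m_{li}\zeta_i)_{0\le i\le N}\bigr),\qquad0\le l\le R .
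\]
By \eqref{eq:det}, the element $\Delta_q\prod_lt^{-l-D}$ has residue
$\widetilde P_n(q)^s$. Hence $\varphi=\Delta_q/\Delta_{q'}$ satisfies
\[
 v(\varphi)=0,\qquad\res\varphi=\bigl(\widetilde P_n(q)/\widetilde P_n(q')\bigr)^s .
\]

Fix an affine model $B'\to B$ of $L(t)$. It does not depend on $n$. Let $b'\in B'$
lie in a sufficiently small dense open set, and let its image $b$ have sufficiently
small canonical height. Such points are dense, because $B$ is small. The fiber of
$X_n$ over $b$ consists of $D$ distinct points. By Proposition~\ref{prop:fibers},
applied to $X_n$, and Lemma~\ref{lem:words}(3), the vector $(e_i)_{i\le N}$ has
height $O(\log D)$ at each of them. These $D$ vectors cut out the span $V_b$ of the
vectors $(m_{li}(b))_i$. So Lemma~\ref{lem:linear}(1) gives
\[
 h(V_b)\le CD\log D .
\]
The points $g^j(b)$ with $d^j\le N$ have bounded height. Hence the vector
$(\zeta_i(b'))_{i\le N}$ has height at most $C\log D$. Now
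Lemmas~\ref{lem:linear}(3) and~\ref{lem:taylor} give
\[
 h^+(\varphi(b'))\le CD\log D+s\,\eta N .
\]
By Proposition~\ref{prop:specialization},
\[
 s\,h\bigl(\widetilde P_n(q):\widetilde P_n(q')\bigr)\le C\,(D\log D+s\,\eta D).
\]
Since $s\ge\eps D$ and $\eta$ is arbitrary, \eqref{eq:o2} follows.

\smallskip\noindent\textbf{Step 4: Conclusion.}
The polynomials $\sigma_n$ have degree $\kappa D_0\ge1$ and are defined over one
finite extension of $K$. By \eqref{eq:power} and \eqref{eq:o2}, they satisfy the
hypothesis of Proposition~\ref{prop:rigidity}. So for large $n$ all their roots are
exceptional points of $p$. In particular, $p(Y)=(Y-c)^d+c$ for some $c$.

Since $p$ has no term in $Y^{d-1}$, we get $p(Y)=Y^d$. Thus $v(a_i)>i\rho$ for all
$i$. By the definition of $\rho$, the polynomial $\widetilde P_0$ then has a root
$\xi\ne0$. But $\xi^{d^n}$ is a nonzero root of $\sigma_n$, and it is not exceptional
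for $Y^d$. This contradiction proves Theorem~\ref{thm:relative}. \qed

\subsection{Proof of Theorem~\ref{thm:triangular}}

After a diagonal conjugacy, all $c_i$ equal $1$. We show by induction on $k$ that
every small irreducible subvariety $X$ is preperiodic. For $k=1$, $X$ is the whole
line or a small point.

For $k\ge2$, the map $f$ has the form in Theorem~\ref{thm:relative}, with
$g=(f_1,\dots,f_{k-1})$ triangular and monic. The variety $\overline{\pi(X)}$ is small
for $g$, hence preperiodic by induction. Theorem~\ref{thm:relative} shows that $X$
is preperiodic. \qed

\end{document}
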